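\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsthm,amssymb,amsmath}

\def\nca{\operatorname{nca}}
\def\near{\operatorname{near}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Approximate Distance Oracles for Planar Graphs with Failures\\ in Linear Space and Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study approximate distance queries under vertex and edge failures in undirected $n$-vertex planar graphs with word-size integer weights. We give an oracle of size $O(n)$ that reports $(1+\epsilon)$-approximate distances avoiding any $f$ failures in time polynomial in $f$ and $1/\epsilon$ and independent of $n$. Both $f$ and $\epsilon$ may be chosen at query time. For fixed $f$ and $\epsilon$, this removes all logarithmic factors from the space and query time of the oracle of Abraham, Chechik, and Gavoille (STOC 2012) and matches the optimal failure-free bounds of Le and Wulff-Nilsen (FOCS 2021).
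\end{abstract}

\section{Introduction}\label{sec:Intro}
A fault-tolerant distance oracle for an edge-weighted graph $G$ is a data structure that takes two vertices $s,t$ and a set $F$ of $f$ failed vertices and edges, and reports the distance $d_{G-F}(s,t)$ in the graph that remains. If $G$ is a tree, nearest common ancestor queries give linear space and $O(f+1)$ query time. We ask whether planar graphs admit linear space and a query time independent of the number $n$ of vertices, if answers may be too large by a factor of $1+\epsilon$.

Without failures, this question is settled. For fixed $\epsilon$, Thorup~\cite{Thorup} and Klein~\cite{Klein} obtained $O(n\log n)$ space and constant query time. Kawarabayashi, Klein, and Sommer~\cite{KKS} obtained $O(n)$ space and $O(\log^2 n)$ query time, and Wulff-Nilsen~\cite{WN} came within $(\log\log n)^{O(1)}$ factors of the optimum in both measures. Finally, Le and Wulff-Nilsen~\cite{LWN} achieved $O(n)$ space and constant query time. The same bounds follow from the tree covers of Chang et al.~\cite{Covers}.

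With failures, the best result we know of is the labeling scheme of Abraham, Chechik, and Gavoille~\cite{ACG}. For fixed $\epsilon$ and weights in $[1,M]$, it gives an oracle with $\tilde O(n)$ space and $\tilde O(f^2)$ query time, where $\tilde O(\cdot)$ hides factors polynomial in $\log n$ and $\log M$. To our knowledge, linear space with constant query time was not known even for one failed edge. We obtain it for any constant number of failed vertices and edges.

\begin{theorem}\label{Thm:Main}
Let $G$ be an undirected $n$-vertex planar graph whose edge weights are positive integers that fit in a machine word. In polynomial time, one can build a deterministic data structure of $O(n)$ words with the following property. Given vertices $s,t$, a set $F$ of $f$ vertices and edges, and $0<\epsilon\le1$, it returns a value between $d_{G-F}(s,t)$ and $(1+\epsilon)d_{G-F}(s,t)$ in worst-case time $((f+2)/\epsilon)^{O(1)}$.
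\end{theorem}

All hidden constants are absolute, so one structure serves every $f$ and $\epsilon$. The space is optimal, since queries with small enough $\epsilon$ recover all the weights of a path. The theorem extends to graphs of bounded genus (Theorem~\ref{Thm:Genus}). Our aim is to remove the dependency on $n$, and the degree of our polynomial is large. The oracle of~\cite{ACG} is therefore still faster, though larger, when there are many failures. Unlike the failure-free oracle of~\cite{LWN}, ours needs the weights to be word-size integers.

We use Thorup's recursive decomposition of $G$ along the paths of a shortest path tree. As in~\cite{WN}, we skip many levels of the decomposition with shortcuts, so that errors accumulate over only a few steps. For us, a shortcut represents the part of $G$ between a region and one of its descendants, and a query cuts $G$ into $O(f+1)$ such parts. We cannot afford to store the shortcuts of every vertex. Following~\cite{KKS,LWN}, we therefore divide $G$ into small pieces and keep the bulk of the data on their borders.

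The difficulty is that a path may enter and leave a piece containing a failure many times, and we have no time to scan the border of the piece. However, a path of length $d$ from $s$ only visits a window of the graph, namely the vertices whose distance from the root is within $d$ of that of $s$. Consider a region containing a failure. If the border of the failure's piece meets the region inside the window, then that part of the border supplies the shortcuts we need. Otherwise, inside the window, the piece is sealed off from the rest of the region. Each crossing of the region then either misses the failure or stays in one piece, where we recurse. A second difficulty is that $d$, and hence the window, is unknown, and a binary search for it would take too long. We overcome this by listing a few shortcuts that suffice for all windows at once.

\subsection{Related work}
For connectivity in planar graphs under failures, Borradaile, Pettie, and Wulff-Nilsen~\cite{BPW} gave a linear-space oracle whose time bounds are those of sorting and searching among $f$ integers. For exact distances in planar digraphs, Charalampopoulos, Mozes, and Tebeka~\cite{CMT} obtained $\tilde O(n)$ space and $\tilde O(\sqrt{fn})$ query time, as well as tradeoffs. We borrow their way of coping with failed vertices of high degree, which is to store only paths that are internally disjoint from a boundary. Boneh et al.~\cite{Boneh} gave approximate distance labels of polylogarithmic size for planar digraphs with one failure. For vertex failures in general graphs, see Duan, Gu, and Ren~\cite{DGR} and Long~\cite{Long}.

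\subsection{Organization of the paper}
Section~\ref{sec:Prelim} describes the two decompositions of $G$, and Section~\ref{sec:Good} shows how they interact with a set of failures. A query runs in two phases, both of which may query the pieces. The first phase (Section~\ref{sec:PhaseI}) lists a few candidates for the scale of the distance. The second (Section~\ref{sec:PhaseII}) approximates the distance at a given scale. Section~\ref{sec:Oracle} deals with the pieces and completes the proof, and Section~\ref{sec:Concl} lists open problems.

\section{Preliminaries}\label{sec:Prelim}
The \emph{size} of a graph is its number of vertices and edges, and $|P|$ is the length of a path $P$. For a path or tree $T$, we write $T[u,v]$ for its $uv$-path. A node of a rooted tree is an ancestor of itself, and $\nca$ denotes the nearest common ancestor.

We work in the Word-RAM with multiplication and word size $w\ge\log n$. All numbers, including $\lceil1/\epsilon\rceil$, have $O(w)$ bits. We use the following static structures, each with linear space, constant worst-case query time, and deterministic polynomial construction time: dictionaries~\cite{FKS}, nearest common ancestors~\cite{HT}, level ancestors~\cite{BF}, and fusion trees for rank queries among $w^{O(1)}$ integers~\cite{FW}. The most significant set bit of a word can also be found in constant time~\cite{FW}.

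Let $k\ge2$ be a power of two. A \emph{$k$-query} is a triple $(s,t,F)$, where $F$ is a set of at most $k$ vertices other than $s$ and $t$. Its answer is an integer or $\infty$, and must lie between $d_{G-F}(s,t)$ and $(1+1/k)d_{G-F}(s,t)$.

We first normalize the graph. Let $W_0\ge1$ be its total weight and call an edge of weight $5W_0$ \emph{heavy}. Connect the components with heavy edges and fix an embedding. Subdivide every edge, giving both halves the old weight. Then put a new vertex in every face and join it by a heavy edge to each vertex occurrence on the boundary walk of the face. The failure of an edge becomes the failure of its subdividing vertex. Finite distances are doubled, and infinite ones remain at least $5W_0$. Hence an answer $x$ in the new graph translates to $\lfloor x/2\rfloor$ if $x\le4W_0$, and to $\infty$ otherwise.

The size grows by only a constant factor. Until Section~\ref{sec:Oracle}, $G$ denotes the normalized graph, $n$ its size, and $W$ its total weight. Every face is a triangle on three distinct vertices. Parallel edges may occur and do no harm.

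\subsection{Recursive decomposition}
Fix a shortest path tree $T$ of $G$. The \emph{level} $\ell(v)$ of a vertex is its distance from the root, so $|\ell(u)-\ell(v)|\le d_G(u,v)$. A path in $T$ from a vertex down to a descendant is \emph{vertical}. Such a path is a shortest path in $G$, and levels increase along it. Levels and $\nca$ queries give $d_T(u,v)$ in constant time. They also tell whether $x\in T[u,v]$, which holds exactly when $d_T(u,x)+d_T(x,v)=d_T(u,v)$.

The duals of the edges outside $T$ form a spanning tree $T^*$ of the dual graph, of maximum degree three. The following decomposition is standard; compare~\cite{Thorup,WN}.

\begin{lemma}\label{Lem:Decomp}
There is a binary tree $\mathcal T$ of height $O(\log n)$ whose nodes, called \emph{regions}, are sets of faces inducing subtrees of $T^*$. The root contains all faces, the leaves are the single faces, and each non-leaf region is the disjoint union of its two children. At most four edges of $T^*$ leave any region.
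\end{lemma}
\begin{proof}
We split a region by deleting an edge of its subtree. If at most three edges leave the region, choose an edge with at most $3/4$ of the faces on either side. If four edges leave it, the minimal subtree of $T^*$ containing them has two vertices of degree three, and we choose an edge between these. Then three edges leave each child. So at least every other split on a root-to-leaf path is balanced.
\end{proof}

The \emph{position} of a face is its rank in the left-to-right order of the leaves of $\mathcal T$. Each region is an interval of positions.

A \emph{zone} is a region $R$, or a difference $R\setminus R'$ where $R'$ is a descendant of $R$. The differences are our shortcuts, and empty ones are ignored throughout. A face $\phi$ \emph{owns} the zones $R$ and $R\setminus R'$ for all regions $R\supseteq R'$ containing $\phi$. Thus it owns $O(\log^2n)$ zones. If $\phi\in R$, then $\phi$ owns both children of $R$, as well as $X\setminus R$ for every ancestor $X$ of $R$.

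\subsection{Zone boundary structure}
Let $Z$ be a zone. Its \emph{boundary} $\partial Z$ is the subgraph formed by the edges with exactly one incident face in $Z$. A vertex is \emph{interior} to $Z$ if all its incident faces are in $Z$. Every other vertex on a face of $Z$ belongs to $\partial Z$.

A \emph{fan} at a vertex $v\in\partial Z$ is a maximal run of consecutive faces of $Z$ around $v$. It is delimited by two edges of $\partial Z$, and each edge of $\partial Z$ at $v$ delimits exactly one fan at $v$. The fan is \emph{regular} if its delimiting edges are the parent edge of $v$ in $T$ and the parent edge of a child of $v$. Otherwise it is \emph{irregular}.

Regular fans at $v$ and at a child $v'$ of $v$ are \emph{consecutive} if the parent edge of $v'$ delimits both. They then share the face of $Z$ on this edge. A \emph{side} of $Z$ is a maximal sequence of consecutive regular fans (a regular side) or a single irregular fan. The sides partition the fans. The vertices of a side form a vertical path, with which we often identify it.

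\begin{lemma}\label{Lem:Sides}
Every zone has $O(1)$ sides.
\end{lemma}
\begin{proof}
All degrees in $\partial Z$ are even, and by Lemma~\ref{Lem:Decomp} at most eight of its edges are outside $T$. Each leaf of the forest $\partial Z\cap T$ is an endpoint of one of these edges. The forest therefore has $O(1)$ components, $O(1)$ vertices of degree at least three, and maximum degree $O(1)$. An irregular fan can occur only at such a vertex, at the top vertex of a component, or at an endpoint of an edge of $\partial Z$ outside $T$. So there are $O(1)$ irregular fans.

The lowest fan of a regular side is delimited by the parent edge of some child $v'$. By maximality, the fan at $v'$ delimited by this edge is irregular. That fan determines the side, so there are $O(1)$ regular sides.
\end{proof}

A \emph{bridge} of $Z$ is a path with at least one edge whose edges lie on faces of $Z$, whose internal vertices are interior to $Z$, and whose endpoints are in $\partial Z$. The faces of $Z$ on its first edge belong to a single fan at its first vertex. We say that the bridge \emph{starts} at this fan and at the side containing it. The fan and side where it \emph{ends} are defined in the same way.

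\subsection{Pieces and samples}
Our second decomposition partitions the faces into \emph{pieces}. We write $A(\phi)$ for the piece containing $\phi$, and $G_A$ for the subgraph formed by the edges on the faces of a piece $A$. The graphs $G_A$ have total size $O(n)$. A \emph{border face} is a face that shares an edge with a face of another piece. A \emph{sample} of $A$ is a pair $y=(\phi,v)$, where $\phi\in A$ is a border face and $v$ is a vertex of $\phi$. The sample has level $\ell(y)=\ell(v)$. It has the position of $\phi$, lies in the zones that contain $\phi$, and owns the zones that $\phi$ owns.

\begin{lemma}\label{Lem:Pieces}
For every $r\ge1$, the faces can be partitioned into pieces that are connected in the dual graph and have $O(r)$ faces and $O(\sqrt r)$ samples each, with $O(n/\sqrt r)$ samples in total.
\end{lemma}
\begin{proof}
If $r$ exceeds the number of faces, use one piece. Otherwise apply Frederickson's theorem~\cite{Fred} to the dual graph. It divides the edges into $O(n/r)$ subgraphs, each with $O(r)$ vertices of which $O(\sqrt r)$ are shared with other subgraphs. Assign each dual vertex to one subgraph containing it. If a vertex assigned to a subgraph has a neighbor assigned elsewhere, then one of the two is a shared vertex of that subgraph. As the dual is cubic, each class has $O(\sqrt r)$ border faces. Splitting the classes into connected components creates no new border faces.
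\end{proof}

We call this an \emph{$r$-partition}. We need two searches on it, both of which may report that no sample qualifies.
\begin{itemize}
\item For a piece $A$, a region $R$, and a level $h$, $\near(A,R,h)$ is a sample of $A$ in $R$ whose level is closest to $h$.
\item For a face $\phi$ and an interval $J$, $\lambda(\phi,J)$ is the lowest non-leaf region that contains $\phi$ and a sample of $A(\phi)$ with level in $J$. It is returned together with such a sample.
\end{itemize}

\begin{lemma}\label{Lem:Search}
For $r=\lceil\log n\rceil^{16}$, both searches can be supported in constant time and $O(n)$ space.
\end{lemma}
\begin{proof}
Each sample has two keys, its position and its level. Both searches reduce to finding the predecessor and successor of a value in one key, among the samples of a piece whose other key lies in a given interval. For $\lambda$, this is because one of the two samples next to $\phi$ in position has the deepest $\nca$ with $\phi$ in $\mathcal T$.

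Consider a piece with $m=O(\sqrt r)\le w^{O(1)}$ samples. Fusion trees convert both keys to ranks, with ties broken arbitrarily. We tabulate the answers for every rank of one key and every rank interval of the other whose length is a power of two. Any interval is a union of two of these. The tables take $O(m^2\log^2m)$ bits, which is $O(m^2)$ words. Summed over all pieces, this is $O(\sqrt r\cdot n/\sqrt r)=O(n)$.
\end{proof}

\section{Good Partitions}\label{sec:Good}
Fix an $r$-partition and a $k$-query $(s,t,F)$ with $s\ne t$. Write $h=\ell(s)$ and $d=d_{G-F}(s,t)$. For each $x\in F\cup\{s,t\}$, \emph{mark} the two faces on the parent edge of $x$. If $x$ is the root, use any incident edge instead. At most $4k$ faces are marked. A piece is \emph{marked} if it contains a marked face.

If $s$ or $t$ is interior to a zone, we regard the faces around it as one more irregular fan, called a \emph{terminal side}, and allow bridges to start and end there. Terminal sides occur only in the analysis and never in the stored data.

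\subsection{Good zones}
A \emph{window} is a closed interval $J$ centered at $h$. A vertex, fan, sample, or path is \emph{in $J$} if all its levels are. A face of a zone $Z$ is \emph{tainted} in $Z$ if its piece has a marked face that lies in $Z$. The zone is \emph{good} for $J$ if it is a single face, or if no sample in $J$ has a face that is tainted in $Z$. Otherwise it is \emph{bad}. Zones without marked faces are good, and every ancestor of a bad region is bad.

A side of $Z$ is \emph{safe} if none of its fans in $J$ contains a tainted face. A terminal side in $J$ is never safe, because it contains marked faces.

\begin{lemma}\label{Lem:Dichotomy}
Let $Z$ be good for $J$. A safe regular side of $Z$ has no vertex of $F$ in $J$. Moreover, let $B$ be a bridge of $Z$ in $J$ from side $\sigma$ to side $\sigma'$, and let $\phi$ be a face of $Z$ on its first edge.
\begin{enumerate}
\item[(a)] If $\phi$ is untainted, then $\sigma$ and $\sigma'$ are safe, and no internal vertex of $B$ is in $F$.
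\item[(b)] If $\phi$ is tainted, then neither side is safe. The piece $A=A(\phi)$ is marked, and $G_A$ contains $B$ and the parts of $\sigma$ and $\sigma'$ in $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
A regular fan at a vertex $x\in F$ contains a face on the parent edge of $x$. This face is marked and hence tainted, which proves the first claim.

Call two faces of $Z$ neighbors if they share an edge with an endpoint $v$ in $J$. If one of them, say $\psi$, is tainted, then both belong to the same piece. Otherwise $(\psi,v)$ would be a sample showing that $Z$ is bad.

Let $\Phi$ consist of the faces around the internal vertices of $B$ and the faces of those fans of $\sigma$ and $\sigma'$ that are in $J$. We claim that $\Phi$ is connected under the neighbor relation. Each of these fans is connected, and so is the set of faces around an internal vertex. The fans of a side that are in $J$ are consecutive, and consecutive fans share a face. Finally, the sets at two adjacent vertices of $B$ share a face on the edge between them. This proves the claim.

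Hence either no face of $\Phi$ is tainted, or all of $\Phi$ is tainted and lies in one piece. The second case gives (b). In the first case $\Phi$ has no marked face, so no internal vertex of $B$ is in $F$, which gives (a).
\end{proof}

\subsection{Partitioning the faces into good zones}\label{subsec:Partition}
A \emph{chain} is a maximal downward path in $\mathcal T$ whose regions all contain the same nonempty set of marked faces. We denote a chain by $(X,Y)$, where $X$ is its top and $Y$ its bottom region. Either $Y$ is a marked face, or both children of $Y$ are tops of chains. There are fewer than $8k$ chains, and $\nca$ queries find them in $k^{O(1)}$ time.

Given a window $J$, we partition the faces by applying the following rules to the chain $(X,Y)$ that contains the root.
\begin{enumerate}
\item If $X$ is good, output $X$.
\item If $Y$ is bad, output $X\setminus Y$ and apply the rules to the chains of the two children of $Y$.
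\item If $X$ is bad and $Y$ is good, choose regions $\Pi\supsetneq U$ on the chain with $U$ good. Output $X\setminus\Pi$, $\Pi\setminus U$, and $U$.
\end{enumerate}
The differences that are output contain no marked face. So, whatever choices are made in rule~3, we obtain a partition into at most $24k$ good zones. We call it a \emph{good partition} for $J$. It is \emph{trivial} if its only zone is the root, which has empty boundary. In the \emph{standard} partition, rule~3 takes $\Pi$ to be the lowest bad region on the chain and $U$ its child on the chain.

\begin{lemma}\label{Lem:Standard}
Unless the standard partition for $J$ is trivial, each of its zones is owned by a sample in $J$ of a marked piece. The partition and such samples can be found with $O(k)$ searches and $k^{O(1)}$ additional time.
\end{lemma}
\begin{proof}
A bad region contains a sample in $J$ of a marked piece. In rule~1 take such a sample in the parent of $X$, in rule~2 take one in $Y$, and in rule~3 take one in $\Pi$. In each case it owns the zones that are output.

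A region is bad exactly when it is an ancestor of $\lambda(\phi,J)$ for some marked face $\phi$, and that search supplies a sample. In rule~3, $\Pi$ is an ancestor of some $\lambda(\phi,J)$. Then $\phi\in Y$, and since $\lambda(\phi,J)$ is bad, it lies above $Y$. So $\Pi=\lambda(\phi,J)$, and $\Pi$ is found among the results of the searches.
\end{proof}

\subsection{Decomposing a shortest path}
\begin{lemma}\label{Lem:Path}
There is an absolute constant $c\ge1$ for which the following holds. Suppose that $d<\infty$ and that the faces are partitioned into at most $24k$ zones. Then there are $q\le ck$ bridges $B_1,\dots,B_q$ of these zones, with $B_i$ leading from $a_i$ to $b_i$, that avoid $F$ and are in $[h-d,h+d]$. With $b_0=s$ and $a_{q+1}=t$, every path $T[b_i,a_{i+1}]$ avoids $F$, and
\[
 \sum_{i=1}^q|B_i|+\sum_{i=0}^qd_T(b_i,a_{i+1})\le d.
\]
\end{lemma}
\begin{proof}
Let $\mathcal Q$ consist of the maximal $F$-avoiding subpaths of the sides of the zones, including terminal sides. There are $O(k)$ sides by Lemma~\ref{Lem:Sides}. A vertex lies on at most two regular sides, one for each face on its parent edge. Hence $|\mathcal Q|=O(k)$. Both $s$ and $t$ lie on paths of $\mathcal Q$.

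Let $P$ be a shortest $st$-path in $G-F$. Its levels are in $[h-d,h+d]$. Given $b_i$, choose $Q\in\mathcal Q$ containing it and let $a_{i+1}$ be the last vertex of $P$ on $Q$. Stop if $a_{i+1}=t$. Otherwise let $b_{i+1}$ be the next vertex of $P$ that lies on a side, and put $B_{i+1}=P[a_{i+1},b_{i+1}]$. No path $Q$ is chosen twice, so $q\le|\mathcal Q|$. The path $T[b_i,a_{i+1}]$ is a subpath of $Q$. It therefore avoids $F$ and, being vertical, is no longer than $P[b_i,a_{i+1}]$. This gives the inequality.

It remains to see that $B_i$ is a bridge. Its internal vertices lie on no side, so each is interior to some zone. Adjacent vertices share a face, so this is the same zone $Z$ for all of them. If there is no internal vertex, let $Z$ be a zone containing a face on the only edge. Each endpoint is in $\partial Z$ or interior to $Z$. In the latter case it is on no zone boundary, so its side is a terminal side of $Z$.
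\end{proof}

In a good partition for a window containing $[h-d,h+d]$, we say that $B_i$ has \emph{type}~(a) or~(b) according to the case of Lemma~\ref{Lem:Dichotomy} that applies to it.

\section{The First Phase}\label{sec:PhaseI}
In this section and the next, we assume that $k\le\log n$ and use the $r$-partition with $r=\lceil\log n\rceil^{16}$. Larger $k$ are treated in Section~\ref{subsec:Large}. Each face stores its piece. A dictionary of size $O(n)$ tells whether a vertex belongs to $G_A$ and gives its name there. A \emph{local query} for $u,v\in V(G_A)\setminus F$ is the $4k$-query $(u,v,F\cap V(G_A))$ in $G_A$, where $A$ is a marked piece.

A \emph{scale} is a power of two in $[1,2W)$. There are $O(w)$ scales, and Phase I narrows them down to a few.

\begin{lemma}\label{Lem:PhaseI}
Phase I uses $O(n)$ space, $k^{O(1)}$ time, and $k^{O(1)}$ local queries. It outputs $k^{O(1)}$ scales. If $d<\infty$, one of these scales $\Delta$ satisfies $d\le\Delta<2d$.
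\end{lemma}

\subsection{Preprocessing}
The \emph{coarse record} of a zone $Z$ at level $h'$ contains $h'$ and the following items, when they exist.
\begin{itemize}
\item For each side, traversed downwards: its last vertex, its last vertex of level at most $h'$, and its first vertex of level greater than $h'$.
\item For each ordered pair of sides, not necessarily distinct: the endpoints and length of a bridge $B$ from the first to the second that minimizes $|B|+|\ell(a)-h'|$, where $a$ is the first vertex of $B$.
\end{itemize}
By Lemma~\ref{Lem:Sides}, a coarse record takes $O(1)$ words. Call a region \emph{$A$-branching} if both it and its sibling contain a sample of $A$. A piece $A$ with $m$ samples has at most $2m$ such regions. The preprocessing has three steps.

\paragraph{Step 1:} For each sample $y$, store the coarse records at level $\ell(y)$ of all zones it owns.

\paragraph{Step 2:} For each piece $A$, each sample $y$ of $A$, and each $A$-branching region $U$ not containing $y$, let $\Pi$ be the lowest region containing $y$ and $U$. Store the coarse records of $\Pi\setminus U$ and $U$ at level $\ell(y)$.

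\paragraph{Step 3:} For each face $\phi$, store a vector of $O(\log n)$ bits telling which of its ancestors in $\mathcal T$ are $A(\phi)$-branching. Given a region $Y$ containing $\phi$, we can then find the lowest $A(\phi)$-branching ancestor of $Y$ in constant time, using a mask, a most significant bit, and a level ancestor query.

\medskip
The records are kept in dictionaries. Step 1 takes $O(n\log^2n/\sqrt r)$ words. Step 2 takes $O(m^2)$ words for a piece with $m$ samples, which sums to $O(n)$ as in Lemma~\ref{Lem:Search}. Step 3 takes $O(n)$ words. The total is $O(n)$.

\subsection{Query}
We first collect a list $\mathcal L$ of $O(k^2)$ coarse records. For every chain $(X,Y)$ and every marked face $\phi\in Y$, put $A=A(\phi)$ and perform the following steps. A step is skipped if an object it needs does not exist.
\begin{enumerate}
\item[(i)] Let $y=\near(A,Y,h)$. Collect the records at level $\ell(y)$ of $X\setminus Y$ and of the children of $Y$.
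\item[(ii)] Let $\Pi=\lambda(\phi,\mathbb R)$ and $y=\near(A,\Pi,h)$. If $\Pi$ and one of its children $U$ are on the chain, collect the records at level $\ell(y)$ of $X\setminus\Pi$, $\Pi\setminus U$, and $U$.
\item[(iii)] Let $U$ be the lowest $A$-branching ancestor of $Y$, and let $y=\near(A,X,h)$. If $U$ is on the chain and does not contain $y$, let $\Pi$ be the lowest region containing $y$ and $U$. Collect the records at level $\ell(y)$ of $X\setminus\Pi$, $\Pi\setminus U$, and $U$.
\end{enumerate}
The last two records in (iii) were stored in Step 2, and all the others in Step 1. The list is built without reference to a window, but it serves all windows.

\begin{lemma}\label{Lem:Universal}
For every window $J$, there is a good partition that is trivial or in which every zone has a record in $\mathcal L$ at a level in $J$.
\end{lemma}
\begin{proof}
Since $J$ is centered at $h$, the sample $\near(A,R,h)$ is in $J$ whenever $R$ contains some sample of $A$ in $J$. So if the bottom $Y$ of a chain is bad, step (i) provides suitable records for $X\setminus Y$ and for the children of $Y$. This covers rule~2, and rule~1 when $X$ is not the root.

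Consider rule~3, and let $\Pi^*$ and $U^*$ be the standard choices. As $\Pi^*$ is bad, it contains a marked face $\phi$ and a sample of $A=A(\phi)$ in $J$. Since $\Pi^*$ is on the chain, $\phi\in Y$. If $U^*$ is a single face or contains no sample of $A$, then $\Pi^*=\lambda(\phi,\mathbb R)$, and step (ii) provides records for the standard choice.

Otherwise $U^*$ contains a sample of $A$ but, being good and not a single face, contains none in $J$. Its sibling therefore contains one, so $U^*$ is $A$-branching. The region $U$ of step (iii) thus lies on the chain between $U^*$ and $Y$, and it is good. The sample $y=\near(A,X,h)$ is in $J$, so it does not lie in $U$. It does lie in $X$, so the region $\Pi$ of step (iii) is on the chain. We use this pair $\Pi,U$ in rule~3.
\end{proof}

Next we form a set $S$ of $k^{O(1)}$ vertices. It contains $s$, $t$, the vertices named in the records of $\mathcal L$, and the parents of the vertices of $F$. For each $x\in F$ and each named vertex $z$ that is a proper descendant of $x$ in $T$, it also contains the child of $x$ on $T[x,z]$. Finally we delete $F$ from $S$.

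The following numbers are the \emph{candidates}:
\begin{itemize}
\item $|h'-h|$, for the level $h'$ of each record in $\mathcal L$;
\item the bridge lengths stored in these records;
\item $d_T(u,v)$ for all $u,v\in S$;
\item the answers to the local queries for all $u,v\in S\cap V(G_A)$ and all marked pieces $A$.
\end{itemize}
For each candidate $D$ with $0<D<\infty$, we output the $O(\log k)$ scales in $[D/11,\,2(2ck+1)D]$. The time and the number of local queries are $k^{O(1)}$.

\subsection{Correctness}
Assume $d<\infty$. To prove Lemma~\ref{Lem:PhaseI}, it suffices to find a candidate $D$ with
\begin{equation}\label{eq:Candidate}
 d/(2ck+1)\le D\le11d.
\end{equation}
Apply Lemma~\ref{Lem:Universal} to $J=[h-4d,h+4d]$, and fix a record at a level in $J$ for each zone of the resulting partition, unless it is trivial. If one of these levels $h'$ has $|h'-h|>d$, then $|h'-h|$ satisfies~\eqref{eq:Candidate}. So assume that $|h'-h|\le d$ for all of them.

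Take the bridges $B_i$ of Lemma~\ref{Lem:Path}. For each $i$ we find $a_i',b_i'\in S$ with two properties:
\begin{enumerate}
\item The paths $T[a_i,a_i']$ and $T[b_i,b_i']$ avoid $F$ and have length at most $5d$.
\item Some candidate lies between $d_{G-F}(a_i',b_i')$ and $11d$.
\end{enumerate}
Let $B_i$ lead from side $\sigma$ to side $\sigma'$, and let $h'$ be the level of the record of its zone. In the trivial partition all sides are terminal, and no record is needed.

\paragraph{Type (a):} Both sides are safe, so neither is terminal. Let $B'$ be the bridge stored for $(\sigma,\sigma')$, and let $a_i',b_i'$ be its endpoints. Then
\[
 |B'|+|\ell(a_i')-h'|\le|B_i|+|\ell(a_i)-h'|\le3d.
\]
All levels on $B'$ are thus within $3d$ of $h'$, so $B'$ is in $J$. As it starts at a safe side, Lemma~\ref{Lem:Dichotomy} shows that its internal vertices avoid $F$. If $\sigma$ is a single irregular fan, then $a_i'=a_i$. Otherwise $T[a_i,a_i']$ is a part of a safe regular side in $J$, so it avoids $F$. Its length is at most $5d$. The same holds at the other end. Hence $B'$ is a path in $G-F$, and $|B'|$ is the required candidate.

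\paragraph{Type (b):} Let $A$ be the piece given by Lemma~\ref{Lem:Dichotomy}. If $\sigma$ is terminal, put $a_i'=a_i$. Otherwise, if $\ell(a_i)\le h'$, walk down $\sigma$ from $a_i$ for as long as the vertices have level at most $h'$ and are not in $F$. If $\ell(a_i)>h'$, walk up $\sigma$ for as long as they have level greater than $h'$ and are not in $F$. Let $a_i'$ be the last vertex reached. It is named in the record, or it is the parent or the child on $\sigma$ of a failed vertex. In all cases $a_i'\in S$. The walk stays in $[h-d,h+d]$, so it has length at most $2d$ and lies in $G_A-F$. Define $b_i'$ likewise. Then $d_{G_A-F}(a_i',b_i')\le5d$, and the local query gives the required candidate.

\medskip
Put $b_0'=s$ and $a_{q+1}'=t$. The path $T[b_i',a_{i+1}']$ is contained in the union of $T[b_i',b_i]$, $T[b_i,a_{i+1}]$, and $T[a_{i+1},a_{i+1}']$. So it avoids $F$, and its length is a candidate of value at most $11d$. We now have $2q+1$ candidates, each at most $11d$. By the triangle inequality in $G-F$, their sum is at least $d$. The largest satisfies~\eqref{eq:Candidate}, which proves Lemma~\ref{Lem:PhaseI}.

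\section{The Second Phase}\label{sec:PhaseII}
Phase II receives a scale. It must never underestimate the distance, even when the scale is wrong.

\begin{lemma}\label{Lem:PhaseII}
Phase II uses $O(n)$ space, $k^{O(1)}$ time, and $k^{O(1)}$ local queries. Given a scale $\Delta$, it outputs a value $D_\Delta\ge d$, which is an integer or $\infty$. If $d\le\Delta<2d$, then $D_\Delta\le(1+1/k)d$.
\end{lemma}

\subsection{Preprocessing}
For a given $k$ and a scale $\Delta$, put
\[
 \delta=\left\lceil\frac{\Delta}{32ck^2}\right\rceil
 \qquad\text{and}\qquad
 \eta=\delta-1<\frac{\Delta}{32ck^2}.
\]
Split each side into \emph{segments} by grouping its fans according to $\lfloor\ell(v)/\delta\rfloor$, where $v$ is the vertex of the fan. Levels are integers, so a segment is a vertical path of length at most $\eta$. Its lowest vertex is its \emph{portal}.

The \emph{fine record} of a zone $Z$ at level $h'$, for parameter $k$, has one entry per scale $\Delta$. The entry concerns the $O(k^2)$ segments of $Z$ that contain a vertex with level in $[h'-4\Delta,h'+4\Delta]$, and it lists their portals. For each ordered pair of these segments, not necessarily distinct, take a shortest bridge $B$ that starts at a fan of the first and ends at a fan of the second. If it exists and $|B|\le\Delta$, the entry contains a \emph{link} for $B$. The link consists of the endpoints of $B$, a face of $Z$ on its first edge, and the integer $\lceil|B|/\delta\rceil=O(k^2)$. Its \emph{weight} is $\delta\lceil|B|/\delta\rceil$, which lies between $|B|$ and $|B|+\eta$.

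For $k\le n$, an entry takes $O(k^4\log n)$ bits. There are $O(w)$ scales, so a packed fine record takes $O(k^4\log n)$ \emph{words}. This bound does not involve $w$, which will matter when we apply the construction to graphs much smaller than the input.

For each sample $y$, each zone it owns, and each power of two $k\le\log n$, we store the fine record at level $\ell(y)$. This is $O(\log^7n)$ words for each of $O(n/\log^8n)$ samples, so the space is $O(n)$.

\subsection{Query}
Let $J=[h-3\Delta,h+3\Delta]$. We compute the standard partition for $J$. Unless it is trivial, Lemma~\ref{Lem:Standard} gives a fine record at a level in $J$ for each zone, and we read its entry for $\Delta$.

We then build an undirected graph $H$. Its vertices are $s$, $t$, the parents of the vertices of $F$, and the portals and link endpoints in these entries, except for those that belong to $F$. It has three kinds of edges.
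\begin{enumerate}
\item For $u,v\in V(H)$ such that $T[u,v]$ avoids $F$, there is an edge of weight $d_T(u,v)$.
\item For each marked piece $A$ and $u,v\in V(H)\cap V(G_A)$, there is an edge whose weight is the answer to the local query.
\item A link of a zone $Z$ with both endpoints in $V(H)$ becomes an edge of the same weight, provided that the level of its first vertex is within $2\Delta$ of $h$ and its stored face is untainted in $Z$.
\end{enumerate}
We output $D_\Delta=d_H(s,t)$. To test whether a face is tainted, we inspect the pieces and positions of the $O(k)$ marked faces. The time and the number of local queries are therefore $k^{O(1)}$.

\subsection{Bounding the stretch}
The bridge behind an edge of the third kind has length at most $\Delta$, so it is in $J$. It avoids $F$ by Lemma~\ref{Lem:Dichotomy}(a). Thus every edge $uv$ of $H$, of any kind, has weight at least $d_{G-F}(u,v)$, and $D_\Delta\ge d$.

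Now let $d\le\Delta<2d$, and take the bridges $B_i$ of Lemma~\ref{Lem:Path} for the standard partition. The level of an endpoint of $B_i$ is within $\Delta$ of $h$. If the side at that end is not terminal, this level is within $4\Delta$ of the level of the zone's record, so the entry covers the segment there. All levels in that segment are within $\Delta+\eta\le2\Delta$ of $h$. We again move the endpoints, this time to vertices $a_i',b_i'$ of $H$.

\paragraph{Type (a):} Neither side is terminal. Since $|B_i|\le\Delta$, the two segments have a link, of weight at most $|B_i|+\eta$. Let $a_i',b_i'$ be its endpoints. Each of the two segments is a single irregular fan at an endpoint of $B_i$, or a part of a safe regular side in $J$. So both segments avoid $F$. The stored face belongs to a fan in $J$ of a safe side, so it is untainted. Hence the link is an edge of $H$.

\paragraph{Type (b):} Let $A$ be the piece given by Lemma~\ref{Lem:Dichotomy}. If $B_i$ starts at a terminal side, put $a_i'=a_i$. Otherwise walk down the segment from $a_i$ until the portal is reached or the next vertex is in $F$. The walk ends at a vertex $a_i'$ of $H$ and lies in $G_A-F$. Define $b_i'$ likewise. The local query gives an edge $a_i'b_i'$ of weight at most $(1+\frac1{4k})(|B_i|+2\eta)$.

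\medskip
In both cases, $T[a_i,a_i']$ and $T[b_i,b_i']$ avoid $F$ and have length at most $\eta$. With $b_0'=s$ and $a_{q+1}'=t$, each path $T[b_i',a_{i+1}']$ therefore avoids $F$ and gives an edge of $H$. The total weight of these edges exceeds $\sum_i d_T(b_i,a_{i+1})$ by at most $2q\eta$. Since $4q\eta\le4ck\cdot2d/(32ck^2)=d/(4k)$, Lemma~\ref{Lem:Path} gives
\[
 D_\Delta\le\Bigl(1+\frac1{4k}\Bigr)(d+4q\eta)\le\Bigl(1+\frac1{4k}\Bigr)^2d\le\Bigl(1+\frac1k\Bigr)d.
\]
This proves Lemma~\ref{Lem:PhaseII}.

\section{Obtaining the oracle}\label{sec:Oracle}
The two phases combine into the following reduction.

\begin{lemma}\label{Lem:Reduction}
Let $G$ be a planar graph of size $n$ with positive integer weights of $O(w)$ bits. There is a data structure of $O(n)$ words, together with planar graphs of size $O(\log^{16}n)$ each and $O(n)$ in total, such that for every $k$, a $k$-query in $G$ can be answered with $k^{O(1)}$ time and $k^{O(1)}$ many $4k$-queries in these graphs. Their weights are again positive integers of $O(w)$ bits.
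\end{lemma}

We normalize $G$ and let the small graphs be the graphs $G_A$ of Section~\ref{sec:PhaseI}. If $s=t$, we return $0$. Otherwise, for $k\le\log n$, we run Phase I and return the minimum of $D_\Delta$ over the scales it outputs, or $\infty$ if there are none. This is correct by Lemmas~\ref{Lem:PhaseI} and~\ref{Lem:PhaseII}. For $k>n$ we run Dijkstra's algorithm on $G-F$. It remains to treat the values of $k$ in between.

\subsection{Many failures or high accuracy}\label{subsec:Large}
For each power of two $k$ with $\log n<k\le n$, we use a separate $r$-partition with $r=k^{16}$. We store a dictionary of the edges that separate two of its pieces. For each sample $y$ and each zone it owns, we store the coarse record and the fine record for parameter $k$, both at level $\ell(y)$. Nothing is stored for the other faces. This takes $O((n/k^8)\cdot k^4\log^3n)=O(n/k)$ words, which is $O(n)$ over all $k$.

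At query time, we traverse the dual graph from each marked face without crossing an edge of the dictionary. Pieces are connected, so this lists the marked pieces and their samples in $k^{O(1)}$ time. With these lists, we can test whether a face is tainted, perform the searches by scanning, and answer local queries with Dijkstra's algorithm, all in $k^{O(1)}$ time.

In Phase I, we let $\mathcal L$ consist of all coarse records of all samples of marked pieces. There are $k^{O(1)}$ of them because $\log n<k$. By Lemma~\ref{Lem:Standard}, this list has the property in Lemma~\ref{Lem:Universal}, which is all that the correctness proof uses. The rest of both phases is unchanged. This completes the proof of Lemma~\ref{Lem:Reduction}.

\subsection{Very small graphs}
Apply Lemma~\ref{Lem:Reduction} to the normalized input graph, and then once more to each of the resulting graphs. The total space is $O(n)$. A $k$-query now reduces, in $k^{O(1)}$ time, to $k^{O(1)}$ many $16k$-queries in graphs of size at most $\mu=O((\log\log n)^{16})$. We take $\mu$ to be a power of two. If $16k>\mu$, we answer these queries with Dijkstra's algorithm. Otherwise we use tables, expressing a distance relative to the heaviest edge on a shortest path as in~\cite{LWN}.

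Number the vertices and edges of each small graph, and let $\omega$ be its weight function. Its table has an entry for each of the $2^{O(\mu)}$ triples $(s,t,F)$ with $s\ne t$. If $F$ separates $s$ from $t$, the entry says so. Otherwise let $P$ be a shortest $st$-path avoiding $F$ and let $e$ be a heaviest edge of $P$, with ties broken lexicographically. The entry contains the number of $e$ and the integer $j=\lceil\mu|P|/\omega(e)\rceil\le\mu^2$. We return $\lfloor j\,\omega(e)/\mu\rfloor$, which lies between $|P|$ and $(1+1/\mu)|P|$.

Small graphs with identical tables share one copy. A table is determined by the numbered unweighted graph and by the signs of the linear forms
\[
 \omega(E_1)-\omega(E_2)\qquad\text{and}\qquad\mu\,\omega(E_1)-j\,\omega(e),
\]
taken over all edge sets $E_1,E_2$, edges $e$, and integers $0\le j\le\mu^2$. These are $N=2^{O(\mu)}$ forms in at most $\mu$ variables. An arrangement of $N$ hyperplanes in $\mathbb R^\mu$ has at most $(2N+1)^\mu$ faces of all dimensions, so there are $2^{O(\mu^2)}$ sign patterns. There are $2^{O(\mu\log\mu)}$ unweighted graphs. The distinct tables therefore take $2^{O(\mu^2)}=n^{o(1)}$ words together. Each small graph stores its own edges and weights and a pointer to its table, for $O(n)$ words in total.

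To answer a query as in Theorem~\ref{Thm:Main}, we return $\infty$ if $s$ or $t$ has failed. Otherwise we replace failed edges by their subdividing vertices and make a $k$-query, where $k$ is the smallest power of two that is at least $\max\{2,f,1/\epsilon\}$. All records and tables are obtained from polynomially many shortest path computations, so the preprocessing is deterministic and polynomial in $n$ and $w$. This proves Theorem~\ref{Thm:Main}.

\subsection{Graphs of bounded genus}
\begin{theorem}\label{Thm:Genus}
For every fixed $g$, Theorem~\ref{Thm:Main} holds for graphs of orientable genus at most $g$, with constants depending on $g$.
\end{theorem}
\begin{proof}
Planarity was used in three places. The first is the normalization, which needs a cellular embedding of the connected graph. One of genus at most $g$ can be found in polynomial time~\cite{Mohar}. The normalized graph has size $O(n+g)$, and it and its subgraphs $G_A$ have genus at most $g$.

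The second is the tree $T^*$. The duals of the edges outside $T$ now consist of a dual spanning tree $T^*$ and at most $2g$ further edges~\cite{Eppstein}. Lemma~\ref{Lem:Decomp} is unchanged. The boundary of a zone has at most $8+2g$ edges outside $T$, so the proof of Lemma~\ref{Lem:Sides} still applies.

The third is Frederickson's division. Its construction needs only balanced separators of size $O(\sqrt N)$ in vertex-weighted $N$-vertex subgraphs, and these can be computed for fixed genus~\cite{GHT}.
\end{proof}

\section{Concluding Remarks}\label{sec:Concl}
For any fixed number of failures and fixed $\epsilon$, approximate distances in planar graphs with word-size integer weights can be reported in constant time from linear space. Since $\epsilon$ is part of the query, the oracle also gives short distances exactly. A first query with $\epsilon=1$ returns some $D\le2d$, and a second with $\epsilon=1/(D+1)$ returns the distance $d$ itself, in time $(f+d+2)^{O(1)}$.

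We have optimized neither the preprocessing time nor the degree of the query time. Can linear space be combined with near-linear preprocessing, and with a query time that is nearly linear in $f$, as it can for connectivity~\cite{BPW}?

Our space bound relies on there being only $O(w)$ scales. Light edges cannot simply be contracted when vertices may fail, and we leave open the case of arbitrary real weights. The corresponding questions for minor-free graphs and for planar digraphs are also left open.

\end{document}
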